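# Slater determinants minimize the entropy of every fermionic reduced density matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $k$-particle reduced density matrix of any state of $N$ fermions has von Neumann entropy at least $\log\binom Nk$. For $0<k<N$, equality holds only for Slater determinants. This settles a conjecture of Carlen, Lieb and Reuvers ($k=2$) and its extension by Reuvers to all $k$. We also prove the stronger Carlen–Lieb–Reuvers conjecture that Slater determinants maximize the Hilbert–Schmidt norm of the two-particle matrix. For fixed higher $k$ we obtain the asymptotically sharp Hilbert–Schmidt bound. For even $k$ and large even $N$ we obtain the exact dimension-free bound on the largest eigenvalue. The proofs use partial swaps between two blocks of tensor factors.

## 1. Introduction

Let $\mathcal H$ be a separable complex Hilbert space, and let $\Lambda^n\subset\mathcal H^{\otimes n}$ be the antisymmetric subspace. For a density matrix $\rho$ on $\Lambda^N$, $N\ge2$, put
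$$\rho_k=\operatorname{Tr}_{k+1,\dots,N}\rho,\qquad \Gamma_k=\binom Nk\rho_k,\qquad S(\rho_k)=-\operatorname{Tr}\rho_k\log\rho_k ,$$
with $\rho_0=1$. For a Slater determinant, $\Gamma_k$ is a projection of rank $\binom Nk$.

Carlen, Lieb and Reuvers [3, Conjectures 2.4 and 2.5] conjectured that, for $k=2$, every state satisfies
$$S(\rho_k)\ge\log\binom Nk \tag{E}$$
and, more strongly,
$$\operatorname{Tr}\Gamma_k^2\le\binom Nk. \tag{HS}$$
Reuvers [13, Conjecture 5.10] stated both for all $k$.

### Previous results

- For $k=1$, both inequalities follow from the Pauli principle $\rho_1\le1/N$ (Coleman [5]), and $k=N-1$ reduces to this case. Reuvers [14] recently extended this case to arbitrary Young diagrams.
- Christiansen [4] proved $\operatorname{Tr}\Gamma_2^2\le\frac54N^2$, and hence $S(\rho_2)\ge\log\frac{(N-1)^2}5$.
- Lemm [7] proved for pure states that $S(\rho_k)$ is concave in $k$ and nondecreasing up to $N/2$.
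- Visconti [15] proved $\operatorname{Tr}\Gamma_k^2\le C_kN^k$ with a non-optimal constant, and hence $S(\rho_k)\ge k\log N-O_k(1)$.
- Yang [16] proved $\|\Gamma_2\|\le N/2$. Yang [17] and Bell [1] proved $\|\Gamma_k\|\le C_kN^{\lfloor k/2\rfloor}$ with a non-optimal constant. Yang conjectured that pairing states maximize $\|\Gamma_k\|$ when $k$, $N$ and $\dim\mathcal H$ are even. See [3, §3], and [10] for special cases. The dimension-free form of this conjecture is $\|\Gamma_k\|\le\binom{N/2}{k/2}$.

### New results

**Theorem 1.** For every state on $\Lambda^N$ and all $0\le j\le k$ with $j+k\le N$,
$$S(\rho_k)-\log\binom Nk\ \ge\ S(\rho_j)-\log\binom Nj .$$
In particular, (E) holds for all $k$ and $N$. For $1\le k\le N-1$, equality holds in (E) if and only if $\rho$ is the projection onto a Slater determinant.

**Theorem 2.** For every state on $\Lambda^N$,
$$\operatorname{Tr}\Gamma_2^2\le\binom N2 .$$
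For $N\ge3$, equality holds if and only if $\rho$ is the projection onto a Slater determinant.

These theorems settle the two conjectures quoted from [3], and (E) for all $k$. The method also gives two further bounds.

**Theorem 3.** For each even $k\ge2$ there is $N_0(k)$ such that, for all even $N\ge N_0(k)$ and every state on $\Lambda^N$,
$$\|\Gamma_k\|\le\binom{N/2}{k/2}.$$
This is the best bound independent of $\dim\mathcal H$. For $k=4$ it holds for all even $N\ge4$.

**Theorem 4.** For $1\le k\le N-1$ and every state on $\Lambda^N$,
$$\operatorname{Tr}\Gamma_k^2\le \frac{N^N}{k^k(N-k)^{N-k}} .$$
For fixed $k$, the supremum of $\operatorname{Tr}\Gamma_k^2$ over all $\mathcal H$ and all states is $(1+o(1))\binom Nk$ as $N\to\infty$.

We do not prove the exact inequality (HS) for general $k\ge3$, or Yang's conjecture outside the range of Theorem 3.

### Method

We start from the partial-swap witnesses that Li [8], building on Pate [11], used to prove immanant inequalities. A swap of some factors between two tensor blocks has nonnegative expectation on product vectors. After Young projectors are applied to the blocks, its value on each Pieri component is explicit. Comparing these two descriptions gives inequalities.

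We take both blocks antisymmetric. The main additional step is Proposition 6. A single tensor contraction can be read either as a swap of $k-1$ factors or as a swap of $k$ factors, with opposite fermionic signs. This bounds the swap on both sides by a relative modular operator. A resolvent argument in the style of Petz [12] then gives the sharp entropy increment. The use of an odd operator together with its adjoint is related to the anticommutator arguments of Bell [1] and Christiansen [4].

We assume $\dim\mathcal H<\infty$ until Section 7, which treats infinite dimension and the cases of equality. Theorems 2–4 bound convex functions of $\rho$, so it suffices to prove those bounds for pure states.

## 2. Partial swaps of antisymmetric blocks

Let $0\le i\le p\le q$. Consider the unitary on $\mathcal H^{\otimes p}\otimes\mathcal H^{\otimes q}$ that exchanges the first $i$ factors of the first block with the first $i$ factors of the second. Let $W_i$ be its compression to $\Lambda^p\otimes\Lambda^q$, and put
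$$U_i=\binom pi\binom qiW_i .$$
For unit vectors $\alpha\in\Lambda^p$ and $\psi\in\Lambda^q$,
$$\langle\alpha\otimes\psi,W_i(\alpha\otimes\psi)\rangle=\operatorname{Tr}(\rho_i^\alpha\rho_i^\psi)\ge0. \tag{1}$$
This is the partial-swap positivity of [8, 11].

The eigenvalues of $U_i$ are classical: up to sign, they are the Eberlein polynomials of the Johnson scheme [6]. We include a proof using the standard $SU(2)$ action on two copies of a fermionic system. The relation of this two-copy structure to reduced purities is discussed in [2].

**Lemma 5.** Put $m=q-p$. There are mutually orthogonal projections $\Pi_0,\dots,\Pi_p$ on $\Lambda^p\otimes\Lambda^q$, some possibly zero, which sum to the identity and satisfy
$$\sum_{i=0}^pU_iz^i=\sum_{t=0}^p\Big[(1+z)^{p-t}\sum_{h=0}^t\binom th\binom{m+t}h(-z)^h\Big]\Pi_t . \tag{2}$$

*Proof.* Identify $\Lambda^p\otimes\Lambda^q$ with the sector of the fermionic Fock space over $\mathcal H\otimes\mathbb C^2$ that has $p$ particles of type $a$ and $q$ of type $b$. For the action of $SU(2)$ on $\mathbb C^2$, this is the weight space of weight $m/2$ in the $(p+q)$-particle space. Let $\Pi_t$ project onto its part of spin $m/2+t$, for $0\le t\le p$.

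Let $R_\theta$ be the unitary induced by
$$a_r^*\mapsto\cos\theta\,a_r^*+\sin\theta\,b_r^*,\qquad b_r^*\mapsto\cos\theta\,b_r^*-\sin\theta\,a_r^*,$$
where $r$ indexes an orthonormal basis of $\mathcal H$. We compute its compression to the sector in two ways.

A term of the substitution stays in the sector exactly when the same number $i$ of particles of each type change type. Put $E=\sum_r b_r^*a_r$, and let colons denote normal ordering. These terms contribute
$$(-1)^i\sin^{2i}\theta\,\cos^{p+q-2i}\theta\;\frac{:\!(EE^*)^i\!:}{(i!)^2}.$$
Since $-\!:\!EE^*\!:\;=\sum_{r,s}a_s^*a_r\,b_r^*b_s$, we have
$$(-1)^i:\!(EE^*)^i\!:\;=\sum a_{s_1}^*\cdots a_{s_i}^*a_{r_i}\cdots a_{r_1}\;b_{r_1}^*\cdots b_{r_i}^*b_{s_i}\cdots b_{s_1}=(i!)^2U_i .$$
Hence the compression of $R_\theta$ is
$$\sum_i\sin^{2i}\theta\,\cos^{p+q-2i}\theta\;U_i. \tag{3}$$

Next, realize spin $m/2+t$ on homogeneous polynomials in $x,y$ of degree $m+2t$. The relevant weight vector is $x^ty^{m+t}$. Its coefficient in $(x\cos\theta+y\sin\theta)^t(y\cos\theta-x\sin\theta)^{m+t}$ is
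$$\sum_h(-1)^h\binom th\binom{m+t}h\sin^{2h}\theta\,\cos^{m+2t-2h}\theta .$$
So (3) acts by this scalar on the range of $\Pi_t$. Divide by $\cos^{p+q}\theta$ and set $z=\tan^2\theta$. ∎

Define the signed full swap
$$K_{p,q}=(-1)^pW_p .$$
It acts as the identity on $\Lambda^{p+q}$. By the coefficient of $z^p$ in (2), its eigenvalue on the range of $\Pi_t$ is
$$(-1)^{p-t}\binom{m+t}t\Big/\binom qp .$$
The absolute values are nondecreasing in $t$. The value is $1$ at $t=p$ and, if $p\ge1$, it is $-p/q$ at $t=p-1$. Thus for $q\ge1$,
$$-\frac pq\le K_{p,q}\le1. \tag{4}$$

## 3. The swap is dominated by a modular operator

Fix a unit vector $\psi\in\Lambda^N$, with marginals $\rho_j$, and an integer $1\le k\le(N+1)/2$. Put
$$l=N-k,\qquad c=\frac k{l+1}\in(0,1],\qquad \mathcal K=\operatorname{ran}\rho_{k-1}\otimes\operatorname{ran}\rho_l\subset\Lambda^{k-1}\otimes\Lambda^l .$$
On $\mathcal K$ define the positive definite operator
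$$D=\rho_{k-1}\otimes\rho_l^{-1},$$
and let $K$ be the compression of $K_{k-1,l}$ to $\mathcal K$.

**Proposition 6.** On $\mathcal K$,
$$-c\le-\frac{k-1}l\le K\le1\qquad\text{and}\qquad -D\le K\le cD. \tag{5}$$
Moreover, $\operatorname{ran}\rho_{N-1}\subset\mathcal K$, and $K\xi=\xi$ for all $\xi\in\operatorname{ran}\rho_{N-1}$.

*Proof.* The first chain follows from (4) and $k\le l+1$. The support of a bipartite state lies in the tensor product of the supports of its marginals. Therefore $\operatorname{ran}\rho_{N-1}\subset\mathcal K\cap\Lambda^{N-1}$, which gives the last assertion.

For the second chain, take a Schmidt decomposition
$$\psi=\sum_s\sqrt{\mu_s}\,f_s\otimes g_s,\qquad \mu_s>0,\quad f_s\in\Lambda^k,\quad g_s\in\Lambda^l .$$
Write an arbitrary $x\in\mathcal K$ as $x=\sum_sx_s\otimes g_s$, and define
$$X=\sum_s\mu_s^{-1/2}|x_s\rangle\langle f_s|:\ \mathcal H^{\otimes k}\to\mathcal H^{\otimes(k-1)} .$$
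Then $x=(X\otimes1)\psi$. Apply the adjoint to the first $k-1$ factors of $\psi$ to get
$$y=(X^*\otimes1)\psi\in\Lambda^k\otimes\Lambda^{l+1}.$$
Its squared norm is
$$\|y\|^2=\operatorname{Tr}(\rho_{k-1}XX^*)=\sum_s\mu_s^{-1}\langle x_s,\rho_{k-1}x_s\rangle=\langle x,Dx\rangle. \tag{6}$$

Now use coordinates. Let $I,I'$ range over $k$-tuples of basis indices, $J,J'$ over $(k-1)$-tuples, and $R$ over $(N-2k+1)$-tuples. Since $k(k-1)$ is even, $\psi(J,I,R)=\psi(I,J,R)$. Thus
$$x(J',J,R)=\sum_IX(J',I)\,\psi(I,J,R),\qquad y(I',I,R)=\sum_J\overline{X(J,I')}\,\psi(I,J,R).$$
It follows that
$$\begin{aligned}
\langle x,W_{k-1}x\rangle&=\sum_{J,J',R}\overline{x(J,J',R)}\,x(J',J,R)\\
&=\sum_{I,I',J,J',R}\overline{X(J,I')}\;\overline{\psi(I',J',R)}\;X(J',I)\,\psi(I,J,R)\\
&=\sum_{I,I',R}\overline{y(I,I',R)}\,y(I',I,R)=\langle y,W_ky\rangle .
\end{aligned}$$
The signs $(-1)^{k-1}$ and $(-1)^k$ in the signed swaps are opposite, so
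$$\langle x,Kx\rangle=-\langle y,K_{k,l+1}\,y\rangle .$$
By (4), the right side lies between $-\|y\|^2$ and $c\|y\|^2$. Now apply (6). ∎

## 4. The entropy inequality

**Lemma 7.** Let $0<c\le1$. Let $K=K^*$ and $D>0$ be operators on a finite-dimensional Hilbert space such that
$$-c\le K\le1,\qquad -D\le K\le cD .$$
If $\xi$ is a unit vector with $K\xi=\xi$, then $\langle\xi,(\log D)\xi\rangle\ge\log(1/c)$.

*Proof.* From $(1-K)(c+K)\ge0$ we get
$$K^2\le c+(1-c)K .$$
The operator $L=D^{-1/2}KD^{-1/2}$ has spectrum in $[-1,c]$, so $(c-L)(1+L)\ge0$. Multiplying by $D^{1/2}$ on both sides gives
$$KD^{-1}K\le cD-(1-c)K .$$
When we add these two inequalities, the terms linear in $K$ cancel. With $A=1+D^{-1}$ and $B=c(1+D)$, we obtain $KAK\le B$. Since $K^2\le1$, it follows that
$$K(\tau+A)K\le\tau+B\qquad\text{for all }\tau\ge0 .$$

This says that $(\tau+A)^{1/2}K(\tau+B)^{-1/2}$ is a contraction. Its adjoint is then also a contraction, which means
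$$K(\tau+B)^{-1}K\le(\tau+A)^{-1}.$$
Take the expectation in $\xi$, use $K\xi=\xi$, and integrate:
$$0\le\int_0^\infty\big\langle\xi,\big[(\tau+A)^{-1}-(\tau+B)^{-1}\big]\xi\big\rangle\,d\tau=\langle\xi,(\log B-\log A)\xi\rangle .$$
Finally, $A$ and $B$ commute and $BA^{-1}=cD$. Hence $\log B-\log A=\log(cD)$. ∎

**Proof of the inequality in Theorem 1.** First let $\rho$ be pure, and let $1\le k\le(N+1)/2$. By Proposition 6, Lemma 7 applies to every unit vector in $\operatorname{ran}\rho_{N-1}$. Averaging over a spectral decomposition of $\rho_{N-1}$ gives
$$\log\frac{l+1}k\le\operatorname{Tr}(\rho_{N-1}\log D)=-S(\rho_{k-1})+S(\rho_l).$$
Purity gives $S(\rho_l)=S(\rho_k)$. Therefore
$$S(\rho_k)-S(\rho_{k-1})\ \ge\ \log\frac{N-k+1}k=\log\binom Nk-\log\binom N{k-1}.$$

So the sequence $\delta_k=S(\rho_k)-\log\binom Nk$ is nondecreasing for $0\le k\le N/2$. It also satisfies $\delta_k=\delta_{N-k}$. Hence $\delta_k\ge\delta_j$ whenever $j\le\min(k,N-k)$, as claimed.

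For $j\le k$, the difference $S(\rho_k)-S(\rho_j)$ is a conditional entropy. Conditional entropy is a concave function of the state (Lieb–Ruskai [9]). The inequality therefore extends to mixed states. ∎

## 5. The two-particle Hilbert–Schmidt norm

**Proof of the inequality in Theorem 2.** The case $N=2$ is trivial. Let $N\ge3$ and $\rho=|\psi\rangle\langle\psi|$, and put
$$P=\operatorname{Tr}\rho_2^2,\qquad T=\operatorname{Tr}\rho_2^3,\qquad Q=\operatorname{Tr}\big[\rho_2^2(1\otimes\rho_1)\big].$$

*Step 1.* Take $p=2$ and $q=N$ in Lemma 5. The possible joint eigenvalues of $(U_1,U_2)$ are
$$(2,\,1),\qquad(2-N,\,1-N),\qquad\Big(-2N,\,\tbinom N2\Big).$$
The combination $U_2+\frac{N-2}4U_1$ equals $N/2$ at the first and third pairs and is negative at the second. Dividing by $N/2$ gives
$$(N-1)W_2+(N-2)W_1\le1 .$$
Let $\beta\in\Lambda^2$ be a unit eigenvector of $\rho_2$ with eigenvalue $\mu$. Evaluating on $\beta\otimes\psi$ and using (1), we get
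$$(N-1)\mu+(N-2)\langle\beta,(1\otimes\rho_1)\beta\rangle\le1 .$$
Multiply by $\mu^2$ and sum over an eigenbasis:
$$(N-1)T+(N-2)Q\le P. \tag{7}$$

*Step 2.* Use Proposition 6 with $k=2$, so that $l=N-2$ and $c=2/(N-1)$. Let $K$ and $D$ act on particles $2,\dots,N$. By the Schmidt decomposition,
$$w:=(1\otimes1\otimes\rho_{N-2})\psi=(\rho_2\otimes1)\psi .$$
Both $\psi$ and $w$ lie in $\mathcal H\otimes\mathcal K$, and $(1\otimes K)\psi=\psi$. We have $\langle\psi,w\rangle=P$, $\|w\|^2=T$, and
$$\langle w,(1\otimes D)w\rangle=\langle\psi,(1\otimes\rho_1\otimes\rho_{N-2})\psi\rangle=Q .$$
Write $w=P\psi+w^\perp$, so that $\|w^\perp\|^2=T-P^2$. The bounds $-\frac1{N-2}\le K\le cD$ from (5) give
$$P^2-\frac{T-P^2}{N-2}\le\langle w,(1\otimes K)w\rangle\le\frac{2Q}{N-1}.$$
Rearranging,
$$(N-1)^2P^2\le(N-1)T+2(N-2)Q .$$

*Step 3.* Combining this with (7) yields
$$(N-1)^2P^2\le P+(N-2)Q. \tag{8}$$
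The Pauli principle gives $Q\le P/N$. Hence
$$(N-1)^2P\le1+\frac{N-2}N=\frac{2(N-1)}N ,$$
that is, $P\le\binom N2^{-1}$. ∎

Thus Slater determinants minimize every Rényi entropy of $\rho_2$ of order between $0$ and $2$. No order $r>2$ works for all $N$. Indeed, for even $N$ the pairing states of Section 6 give $\rho_2$ an eigenvalue arbitrarily close to $1/(N-1)$, and $(N-1)^{-r}>\binom N2^{1-r}$ for large $N$.

## 6. Norms of higher reduced density matrices

In this section the exterior algebra is normed so that wedge products of distinct orthonormal basis vectors have norm one. Let $\iota_\alpha$ be the adjoint of $\beta\mapsto\alpha\wedge\beta$. For $\alpha\in\Lambda^k$ and a pure state $\psi$, we have $\langle\alpha,\Gamma_k\alpha\rangle=\|\iota_\alpha\psi\|^2$.

### Proof of Theorem 3

Let $k\le N$ be even, and let $\alpha\in\Lambda^k$ and $\psi\in\Lambda^N$ be unit vectors. Apply Lemma 5 with $p=k$, $q=N$ and $m=N-k$. Let $u_i$ and $\pi_t$ be the expectations of $U_i$ and $\Pi_t$ in $\alpha\otimes\psi$. Then
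$$u_0=1,\qquad u_k=\langle\alpha,\Gamma_k\alpha\rangle,\qquad u_i\ge0,\qquad\pi_t\ge0,$$
and
$$u_i=\sum_{t=0}^ke_i(t)\pi_t,\qquad e_i(t)=\sum_h(-1)^h\binom{k-t}{i-h}\binom th\binom{m+t}h. \tag{9}$$
We will find an identity of linear forms in $\pi_0,\dots,\pi_k$,
$$u_k+\sum_{i\text{ odd}}(c_iu_i+d_i\pi_i)=\lambda u_0,\qquad c_i,d_i\ge0, \tag{10}$$
with coefficients depending only on $k$ and $N$. Such an identity implies $\|\Gamma_k\|\le\lambda$.

*Existence for large $N$.* Fix $k$. By (9), $e_i(t)$ is a polynomial in $N$ of degree $\min(i,t)$. Its leading term is
$$(-1)^i\binom ti\frac{N^i}{i!}\quad(t\ge i),\qquad\qquad(-1)^t\binom{k-t}{i-t}\frac{N^t}{t!}\quad(t\le i).$$
Rescale by $\pi_t=t!\,N^{-\lceil t/2\rceil}v_t$ and $\hat u_i=N^{-\lfloor i/2\rfloor}u_i$. The exponent $\min(i,t)-\lfloor i/2\rfloor-\lceil t/2\rceil$ is never positive. It vanishes exactly when $t=i$, or when $i$ is odd and $t=i\pm1$. So, as $N\to\infty$, the linear forms $\hat u_i$ converge coefficientwise:
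$$\hat u_i\longrightarrow\begin{cases}v_i,&i\text{ even},\\ (k-i+1)v_{i-1}-v_i-(i+1)^2v_{i+1},&i\text{ odd}.\end{cases}$$
For the limiting forms,
$$v_0=\hat u_0,\qquad v_{i+1}=\frac{(k-i+1)v_{i-1}-v_i-\hat u_i}{(i+1)^2}\quad(i\text{ odd}).$$
Therefore, in the limit, the $k+1$ forms $\hat u_0$ and $\hat u_i,v_i$ ($i$ odd) are a basis. In this basis, $\hat u_k=v_k$ has a strictly negative coefficient on each $\hat u_i$ and each $v_i$ with $i$ odd. Both properties are open conditions, so they hold for all large $N$. This proves (10) for $N\ge N_0(k)$.

*The value of $\lambda$.* We evaluate (10) on Yang's pairing states. Let $\mathcal H=\mathbb C^{2d}$ with orthonormal basis $(\phi_r)$, and let $\omega=\sum_{r=1}^d\phi_{2r-1}\wedge\phi_{2r}$. Write $k=2s$ and $N=2n$. Let $\alpha$ and $\psi$ be the normalizations of $\omega^{\wedge s}$ and $\omega^{\wedge n}$. We need three facts.

(a) *$u_k\to\binom ns$ as $d\to\infty$.* The vector $\Omega_j=\omega^{\wedge j}/j!$ is a sum of $\binom dj$ orthonormal Slater determinants, and $\iota_{\Omega_s}\Omega_n=\binom{d-n+s}s\Omega_{n-s}$. Hence
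$$u_k=\binom ns\binom{d-n+s}s\Big/\binom ds .$$

(b) *$u_i\to0$ for odd $i$.* The matrix $\rho_i^\psi$ commutes with the compact symplectic group that fixes $\omega$. For odd $i$, every weight of this group on $\Lambda^i$ is nonzero. Its orbit under the Weyl group of signed permutations therefore has at least $2d$ elements. So every eigenspace of $\rho_i^\psi$ has dimension at least $2d$, and $\|\rho_i^\psi\|\le1/(2d)$. Now use (1).

(c) *$\pi_t=0$ for odd $t$.* In the notation of Lemma 5, the three commuting operators
$$\sum_ra^*_{2r-1}a^*_{2r},\qquad\sum_r(a^*_{2r-1}b^*_{2r}+b^*_{2r-1}a^*_{2r}),\qquad\sum_rb^*_{2r-1}b^*_{2r}$$
span a spin-one representation of $SU(2)$. The vector $\alpha\otimes\psi$ lies in an equivariant image of its $(n+s)$-th symmetric power. That power contains only the spins $n+s,\ n+s-2,\dots$. The spin belonging to $\Pi_t$ is $n-s+t$, so only even $t$ occur.

Letting $d\to\infty$ in (10) gives $\lambda=\binom ns$. Fact (a) also shows that this constant is optimal.

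*The case $k=4$.* Here (9) gives the following values.

| $t$ | $e_1(t)$ | $e_3(t)$ | $e_4(t)$ |
|---|---|---|---|
| 0 | $4$ | $4$ | $1$ |
| 1 | $2-m$ | $-3m-2$ | $-m-1$ |
| 2 | $-2m-2$ | $(m+2)(m-1)$ | $\binom{m+2}2$ |
| 3 | $-3m-8$ | $\frac16(m+2)(m+3)(8-m)$ | $-\binom{m+3}3$ |
| 4 | $-4m-16$ | $-4\binom{m+4}3$ | $\binom{m+4}4$ |

Put $\lambda=(m+2)(m+4)/8=\binom{N/2}2$. Comparing the coefficient of each $\pi_t$ verifies the identity
$$u_4+\frac{(m+2)^2}{32}u_1+\frac{m-2}{16}u_3+\frac{\lambda(m+6)}4\Big(\pi_1+\frac{m+8}3\pi_3\Big)=\lambda u_0 .$$
All coefficients are nonnegative when $m\ge2$, that is, when $N\ge6$. The case $N=4$ is trivial. ∎

### Proof of Theorem 4

Take $p=q=N$ in (3) and evaluate on $\psi\otimes\psi$. Since $R_\theta$ is unitary, (1) gives
$$\sum_{i=0}^N\sin^{2i}\theta\,\cos^{2N-2i}\theta\;\operatorname{Tr}\Gamma_i^2\le1 .$$
All terms are nonnegative. Keep the term $i=k$ and choose $\sin^2\theta=k/N$. This gives
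$$\operatorname{Tr}\Gamma_k^2\le\frac{N^N}{k^k(N-k)^{N-k}}\le\Big(\frac{eN}k\Big)^k. \tag{11}$$

We now sharpen the constant by taking powers. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. For an operator $B$ on $\Lambda^j$, let
$$H(B)=\sum_{|I|=|J|=j}B_{IJ}\,a_I^*a_J$$
be its second quantization, where $a_I^*$ creates the Slater basis vector indexed by $I$. Then $\langle\psi,H(B)\psi\rangle=\operatorname{Tr}(B\Gamma_j)$. For $1\le j<N$, (11) gives
$$|\langle\psi,H(B)\psi\rangle|\le(eN/j)^{j/2}\|B\|_2. \tag{12}$$

Let $A=\Gamma_k/\|\Gamma_k\|_2$, and fix an integer $n\ge1$. Since $H(A)\ge0$, Jensen's inequality gives
$$\|\Gamma_k\|_2^n\le\langle\psi,H(A)^n\psi\rangle. \tag{13}$$
By Wick's theorem, $H(A)^n=\sum_{j=k}^{nk}H(B_j)$. Each $B_j$ is a linear combination of antisymmetrized contractions of $n$ copies of the kernel of $A$. The number of terms and their coefficients depend only on $n$ and $k$. No copy is contracted with itself, because $H(A)$ is normally ordered. Attaching the copies one at a time and applying Cauchy–Schwarz gives $\|B_j\|_2\le C_{n,k}$, independently of $\mathcal H$ and $N$.

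For the top term we need a precise bound. Inside a normal-ordered product, all creation and annihilation operators anticommute. Regard $A$ as a unit vector of degree $2k$ in the exterior algebra of $\mathcal H\oplus\overline{\mathcal H}$, with the monomials $a_I^*a_J$ as orthonormal basis. Then $B_{nk}=A^{\wedge n}$.

Let $\beta$ have degree $2(r-1)k$, suppose $A\wedge\beta\neq0$, and let $\varphi$ be the normalization of $A\wedge\beta$. Then
$$\|A\wedge\beta\|^2=|\langle\iota_A\varphi,\beta\rangle|^2\le\|\Gamma_{2k}^\varphi\|\,\|\beta\|^2 .$$
By Theorem 3, $\|\Gamma_{2k}^\varphi\|\le\binom{rk}k$ once $2rk\ge N_0(2k)$. For the finitely many smaller $r$, use the trace bound $\binom{2rk}{2k}$. Induction on $r$ gives
$$\|B_{nk}\|_2^2\le C_k\prod_{r=1}^n\binom{rk}k=C_k\frac{(nk)!}{(k!)^n},$$
with $C_k$ independent of $n$.

Let $M_N$ be the supremum of $\operatorname{Tr}\Gamma_k^2$. Insert (12) into (13). The terms with $j<nk$ contribute $O_{n,k}(N^{(nk-1)/2})$. Therefore
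$$\Big(\limsup_{N\to\infty}\frac{M_N}{N^k}\Big)^n\le C_k\frac{(nk)!}{(k!)^n}\Big(\frac e{nk}\Big)^{nk}\le\frac{C_k\,e\sqrt{nk}}{(k!)^n},$$
by Stirling's inequality. Taking $n$-th roots and letting $n\to\infty$ gives $\limsup M_N/N^k\le1/k!$. Slater determinants give $M_N\ge\binom Nk$. ∎

## 7. Infinite dimension and cases of equality

**Infinite dimension.** Let $P_n\uparrow1$ be finite-rank projections on $\mathcal H$, and put $\sigma^{(n)}=P_n^{\otimes N}\rho P_n^{\otimes N}$. These operators converge to $\rho$ in trace norm, and their marginals converge to those of $\rho$. All the norm inequalities therefore pass to the limit, including (8) for pure states.

For the entropies, note that $\sigma_k^{(n)}\le P_n^{\otimes k}\rho_kP_n^{\otimes k}$. So the decreasingly ordered eigenvalues of $\sigma_k^{(n)}$ are bounded by those of $\rho_k$, and they converge to them. The function $-x\log x$ is increasing on $[0,1/e]$. Hence $S(\sigma_k^{(n)})\to S(\rho_k)$, by dominated convergence if $S(\rho_k)<\infty$ and by Fatou's lemma otherwise. Normalizing $\sigma^{(n)}$ does not change the limit. Thus Theorem 1 holds for separable $\mathcal H$, with infinite entropies allowed.

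**Equality.** Slater determinants give equality in (E) and in Theorem 2. For the converses we use the following observation. If every nonzero eigenvalue of $\rho_1$ equals $1/N$, then $\rho_1$ has rank $N$. The state $\rho$ is then supported on the one-dimensional space $\Lambda^N(\operatorname{ran}\rho_1)$, so it is a Slater projection.

Suppose that equality holds in (E) for some $1\le k\le N-1$. Theorem 1 with $j=1$ gives $S(\rho_1)\le\log N$. Since $\rho_1\le1/N$, every nonzero eigenvalue of $\rho_1$ equals $1/N$, and the observation applies.

Suppose that $N\ge3$ and that a pure state gives equality in Theorem 2. Then (8) forces $Q=P/N$. So the positive operator $1\otimes(1/N-\rho_1)$ annihilates $\rho_2$. Taking the trace gives $\operatorname{Tr}[\rho_1(1/N-\rho_1)]=0$, and the observation applies again.

Finally, suppose that an arbitrary state gives equality in Theorem 2. The squared Hilbert–Schmidt norm is strictly convex. Hence all pure states in a spectral decomposition of $\rho$ give equality and have the same $\rho_2$. They are therefore the same Slater determinant. This completes the proofs of Theorems 1–4. ∎
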